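\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ob}{ob}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{An $S$-Integrality Property for Special Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

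\begin{document}

\begin{abstract}
We prove an $S$-integrality property for special divisors on GSpin Shimura varieties over number fields. Precisely, an integral point which lies on no special divisor, and whose Hodge structure has multiplication by a CM field, meets every special divisor of large enough index above some prime outside any given finite set. The proof uses a transcendence argument in rigid cohomology to bound the power of a prime modulo which a homomorphism from a CM abelian variety can be lifted. For a class of K3 surfaces, we deduce that the Picard rank jumps by a class of every large norm.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the primes at which a fixed arithmetic point of a GSpin Shimura variety meets the special divisor $\cZ(m)$, for one value of $m$ at a time. We treat the points that lie on a unitary Shimura subvariety. For such a point we show that each place contributes a negligible share of the intersection number as $m$ grows. No finite set of primes can therefore account for the intersection once $m$ is large.

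It is known that the union of all the $\cZ(m)$ is met above infinitely many primes. This was proved by Charles \cite{Charles} for a product of two modular curves, by Shankar and Tang \cite{ST} for Hilbert modular surfaces, and by Shankar, Shankar, Tang and Tayou \cite{SSTT} in higher dimension. Tayou \cite{Tayou} extended the last result to points with bad reduction. These proofs show that the local terms are smaller than the global one for most $m$, or on average over $m$. For an individual $m$, the bound on a local term in \cite{SSTT} has the same order as the global term.

In characteristic $p$, Jiang and Shankar \cite{JS} recently passed from averages to every large $m$ prime to $p$, for generically ordinary curves. They show that the space of formal special endomorphisms is defined over a number field and then apply the subspace theorem. They expect the first of these steps to fail in characteristic zero. Over number fields, results of this kind are known on the modular curve: see Habegger \cite{Hab} for integral points, and Herrero, Menares and Rivera-Letelier \cite{HMR} for $S$-integrality with respect to a CM point. The model for such statements is the theorem of Baker, Ih and Rumely \cite{BIR} on torsion points.

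To state our results, let $(L,Q)$ be a quadratic lattice of signature $(b,2)$ with $b\ge3$, maximal among the lattices on which $Q$ takes integer values. Let $\cM$ be the integral model of its GSpin Shimura variety, with special divisors $\cZ(m)$ for $m\ge1$. Let $K$ be a number field and $S$ a finite set of its primes. We fix a point $\cY\in\cM(\OO_K)$ whose generic fiber lies on no special divisor. We say that $\cY$ is \textbf{$S$-integral} with respect to $\cZ(m)$ if the two do not meet above any prime outside $S$. The number field form of the theorem of Jiang and Shankar is the following.

\begin{quest}\label{question}
Is $\cY$ $S$-integral with respect to $\cZ(m)$ for only finitely many $m$?
\end{quest}

An embedding $\sigma:K\hookrightarrow\CC$ determines a Hodge structure $V_\sigma$ on $V=L\otimes\QQ$. By a theorem of Zarhin \cite{Zarhin}, its endomorphism algebra is a totally real field or a CM field. We say that $\cY$ is of \textbf{unitary type} if it is a CM field for some $\sigma$. This does not require $\cY$ to be a CM point; the field may, for instance, be imaginary quadratic. Our first theorem answers Question \ref{question} for these points.

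\begin{thm}[$S$-Integrality for Points of Unitary Type]\label{main}
Suppose that $\cY$ is of unitary type. Then, as $m\to\infty$,
$$\sum_{v\notin S}(\cY.\cZ(m))_v\log Nv\asymp m^{b/2}\log m.$$
In particular, $\cY$ is $S$-integral with respect to $\cZ(m)$ for only finitely many $m$.
\end{thm}

Thus every infinite family of special divisors, however thin, meets $\cY$ above infinitely many primes. For K3 surfaces we obtain the following analogue of \cite[Theorem 1.1]{JS}.

\begin{cor}[Picard Rank Jumps of Every Large Norm]\label{K3}
Let $X$ be a K3 surface over $K$ which has a smooth projective model over the ring of integers of a finite extension of $K$. Suppose that its transcendental lattice is a maximal even lattice of rank at least $5$, with a CM field of Hodge endomorphisms. Then for every sufficiently large $m$ there are a prime $v\notin S$ and a class $\alpha\in\Pic(X_{\overline v})$, orthogonal to $\Pic(X_{\overline K})$, with $\alpha^2=-2m$.
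\end{cor}

The condition on endomorphisms holds, for example, if an automorphism of $X$ multiplies the holomorphic $2$-form by a root of unity of order at least $3$.

The estimate at finite places rests on a statement about abelian varieties. For a prime $v$, let $R$ be the ring of integers of $K_v$ and $\pi$ a uniformizer, and put $R_n=R^{\mathrm{ur}}/\pi^n$. A bar denotes reduction at $v$.

\begin{thm}[Lifting Bound]\label{lifting}
Let $A$ and $B$ be abelian varieties over $K$ with good reduction at $v$, where $B$ is geometrically simple with complex multiplication. Fix a norm on $\Hom(\overline B,\overline A)\otimes\mathbb R$, homomorphisms being taken over $R_1$. There is a constant $C$ such that, if $\psi\in\Hom(\overline B,\overline A)$ lifts to $R_n$, then either
$$n\le C\log(2+\|\psi\|)$$
or a positive multiple of $\psi$ lifts to characteristic zero.
\end{thm}

For two general abelian varieties, compatibility with the Hodge filtrations is a quadratic condition on periods. When the source has complex multiplication the condition becomes linear. At the archimedean places we can then quote the theory of linear forms in abelian logarithms. At a finite place the periods are crystalline, and we prove the required lower bound (Theorem \ref{linear}) by counting sections on infinitesimal neighborhoods of a proper subvariety of the special fiber. Such counts go back to algebraization theorems of Hartshorne \cite{Hartshorne}; see also Bost \cite{Bost}. We also borrow two devices from the complex theory, namely Hirata-Kohno's extra additive variable \cite{HK} and Chudnovsky's use of algebraic local parameters, as developed in \cite{DH,Gaudron}. The global comparison of intersection numbers is that of \cite{SSTT}.

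We note the limits of the result. Our method says nothing about Question \ref{question} when the endomorphism field is totally real. As in \cite{SSTT}, we also assume good reduction everywhere.

The paper is arranged as follows. Section 2 recalls special divisors and the results we need from \cite{SSTT}. In Section 3 we find a CM subvariety of the Kuga--Satake variety. Section 4 contains the rigid cohomology and the count of sections, and Section 5 the transcendence argument. In Section 6 we deduce Theorem \ref{lifting} and bound the distance from $\cY$ to $\cZ(m)$ at every place. Section 7 proves Theorem \ref{main} and Corollary \ref{K3}.

\section{Special Divisors}

\subsection{Definitions}
We follow \cite[\S4]{AGHM} and \cite[\S2]{SSTT}. The stack $\cM$ carries the Kuga--Satake abelian scheme. Over a connected $\cM$-scheme, its endomorphism ring contains a subgroup of \textbf{special endomorphisms}, on which $\beta\circ\beta=Q(\beta)$ defines a positive definite quadratic form. The divisor $\cZ(m)$ parametrizes the special endomorphisms with $Q(\beta)=m$.

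In Sections 2 and 3, $A/K$ is the Kuga--Satake variety of $\cY$. For each $\sigma$, the space $H_1(A_\sigma,\QQ)$ is the Clifford algebra $C(V)$. The Mumford--Tate group of $A_\sigma$ lies in $\mathrm{GSpin}(V)$ and acts by left multiplication. Left multiplication also gives an embedding of Hodge structures
$$V_\sigma\subseteq\End(H_1(A_\sigma,\QQ)),$$
and the point $\cY^\sigma$ determines a lattice $L_\sigma\subset V_\sigma$ preserving $H_1(A_\sigma,\ZZ)$. If $v\nmid\ell$, then under specialization the $\ell$-adic realization of a special endomorphism of $\overline A$ lies in $V_\sigma\otimes\QQ_\ell$.

The Hodge structure $V_\sigma$ has types $(1,-1)$, $(0,0)$, $(-1,1)$, with $h^{1,-1}=1$. Since $\cY_K$ lies on no special divisor, $V_\sigma$ has no nonzero Hodge class, and it is therefore irreducible. For $\lambda\in V_\sigma\otimes\mathbb R$ we write $\lambda^-$ for the projection of $\lambda$ to the negative definite plane underlying $V^{1,-1}\oplus V^{-1,1}$.

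\subsection{The Height Formula}
The distance from $\cY$ to $\cZ(m)$ is recorded at $\sigma$ by the sum
$$\Sigma_\sigma(m)=2\sum_{\substack{\lambda\in L_\sigma,\ Q(\lambda)=m\\ |Q(\lambda^-)|\le m}}\log\frac{m}{|Q(\lambda^-)|}.$$
At a prime $v$ it is recorded by the lattices $\Lambda_1\supseteq\Lambda_2\supseteq\cdots$, where $\Lambda_n$ consists of the special endomorphisms over $R_n$. Let $\Phi_m$ be Bruinier's Green function for $\cZ(m)$.

\begin{thm}[{\cite[\S\S3, 5, 7]{SSTT}}]\label{global}
As $m\to\infty$, the following hold.
\begin{enumerate}
\item $\sum_v(\cY.\cZ(m))_v\log Nv+\sum_\sigma\Phi_m(\cY^\sigma)=O(m^{b/2})$.
\item $\Phi_m(\cY^\sigma)=\Sigma_\sigma(m)-w(m)+o(m^{b/2}\log m)$, where $w(m)\asymp m^{b/2}\log m$.
\item The lattices $\Lambda_n$ have rank at most $b+2$, and
$$(\cY.\cZ(m))_v=\sum_{n\ge1}\#\{\beta\in\Lambda_n:Q(\beta)=m\}.$$
\end{enumerate}
\end{thm}

Part (1) comes from the modularity theorem of Howard and Madapusi Pera \cite{HM}. In \cite{SSTT} the integer $m$ is required to be represented by $L$. This is no restriction, since $L$ is indefinite and, being maximal of rank at least $5$, splits off a hyperbolic plane at every prime.

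\begin{rem}
Theorems \ref{main} and \ref{lifting} for $K$ follow from the same statements for a finite extension of $K$. We will enlarge $K$ when convenient.
\end{rem}

\section{Complex Multiplication}

\subsection{A CM Subvariety}
The following lemma is a simple case of the decomposition of Kuga--Satake varieties studied by van Geemen \cite{vG}.

\begin{lem}\label{factor}
If $\cY$ is of unitary type, then $A_{\overline K}$ contains a nonzero simple abelian subvariety $B$ with complex multiplication.
\end{lem}
\begin{proof}
Let $E=\End(V_\sigma)$ be a CM field. The adjoint with respect to $Q$ induces complex conjugation on $E$ \cite{Zarhin}. Hence the sum $W\subset V\otimes\CC$ of the eigenspaces belonging to a CM type of $E$ is isotropic, and it has half the dimension of $V$. The Mumford--Tate group $\mathrm{MT}$ of $A_\sigma$ commutes with $E$ on $V$, so it preserves $W$.

In the spinor module of $C(V\otimes\CC)$, the vectors killed by $W$ form a line. This line is stable under $\mathrm{MT}$, and so it is fixed pointwise by the derived group. As $C(V\otimes\CC)$ is a sum of spinor modules, the derived group has nonzero invariants in $H_1(A_\sigma,\QQ)$. These invariants form a sub-Hodge structure with commutative Mumford--Tate group. The corresponding abelian subvariety has complex multiplication and is defined over $\overline K$. We take for $B$ any simple subvariety of it.
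\end{proof}

We enlarge $K$ so that $B$ and its endomorphisms are defined over $K$. Like $A$, the variety $B$ has good reduction everywhere.

\begin{lem}\label{restrict}
For every $\sigma$, the restriction map
$$\rho:V_\sigma\to\Hom(H_1(B_\sigma,\QQ),H_1(A_\sigma,\QQ))$$
is an injective morphism of Hodge structures. Its image contains no nonzero Hodge class.
\end{lem}
\begin{proof}
A vector with $Q(\lambda)\ne0$ is invertible in $C(V)$, so $\rho\neq0$. Both assertions follow because $V_\sigma$ is irreducible and has no nonzero Hodge class.
\end{proof}

\subsection{The Hodge Filtration}
For an abelian variety $X/K$ we put $\Omega_X=H^0(X,\Omega^1)\subseteq H^1_{\mathrm{dR}}(X)$. Let $B$ be any geometrically simple CM abelian variety whose endomorphisms are defined over $K$. Choose $\theta\in\End(B)$ generating the CM field, and let $\chi(z)=\sum_jc_jz^j\in\OO_K[z]$ be the characteristic polynomial of $\theta^*$ on $\Omega_B$. The eigenvalues of $\theta^*$ on $H^1_{\mathrm{dR}}(B)$ are distinct, and so
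\begin{equation}\label{kernel}
\ker\bigl(\chi(\theta^*):H^1_{\mathrm{dR}}(B)\to H^1_{\mathrm{dR}}(B)\bigr)=\Omega_B.
\end{equation}
This identity is the only use we make of complex multiplication in the Diophantine arguments.

\section{Rigid Cohomology}

\subsection{Lifting Homomorphisms}
Fix a prime $v$ above $p$, with residue field $\FF$ and absolute value $|\cdot|$. Finite-dimensional $K_v$-vector spaces are given fixed ultrametric norms.

For an abelian variety $\Gamma/\FF$, let $H^1(\Gamma)$ be its first rigid cohomology group over $K_v$. It agrees with $H^1_{\mathrm{cris}}(\Gamma/W(\FF))\otimes K_v$ \cite{Berthelot}. The functor $H^1$ is additive on homomorphisms and takes surjections to injections.

Suppose that $G/K$ has good reduction at $v$ and that $\Gamma\subseteq\overline G$ is an abelian subvariety. Then $H^1(\Gamma)$ is the de Rham cohomology of the \textbf{tube} $]\Gamma[$, the rigid open subspace of points of $G_{K_v}$ reducing into $\Gamma$. In particular $H^1(\overline G)=H^1_{\mathrm{dR}}(G)\otimes K_v$. For $\omega\in\Omega_G\otimes K_v$ we write $\omega|_\Gamma\in H^1(\Gamma)$ for the class of its restriction to the tube.

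If $A$ and $B$ have good reduction at $v$, a homomorphism $\psi:\overline B\to\overline A$ over $\FF$ induces a map
$$\ob(\psi):\Omega_A\otimes K_v\longrightarrow H^1(\overline B)/(\Omega_B\otimes K_v).$$

\begin{lem}[\cite{Messing}, \cite{BO}]\label{messing}
If $\psi$ lifts to $R_n$, then $\|\ob(\psi)\|\ll|\pi|^n$, uniformly in $\psi$ and $n$. If $\ob(\psi)=0$, then $p^j\psi$ lifts to characteristic zero for some $j$.
\end{lem}
\begin{proof}
The maps $\psi^*$ preserve the crystalline lattices, so they are uniformly bounded. For the first claim we may thus assume that $p^2\mid\pi^n$. The ideal $(p^2)$ has topologically nilpotent divided powers. Hence the lift of $\psi$ modulo $p^2$ induces a map on integral de Rham cohomology, which is $\psi^*$ after inverting $p$. Modulo $\pi^n$ this map is the pullback by the lift to $R_n$, and so it respects the Hodge filtrations.

For the second claim, some $p^j\psi$ lifts modulo $p^2$ by Drinfeld's rigidity lemma. It then lifts to $R$ by Grothendieck--Messing theory and Grothendieck's existence theorem.
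\end{proof}

\subsection{Sections on a Tube}\label{tubesect}
Let $G\subseteq\mathbb P^s_K$ be an abelian variety of dimension $d$ with good reduction at $v$. Choose homogeneous coordinates with $X_0(0)\neq0$, and put $x=(1,X_1/X_0,\ldots,X_s/X_0)$. Choose local parameters $t_1,\ldots,t_d\in K(G)$ at the origin. For large $a$, they identify a neighborhood $\Delta_a$ of the origin with the rigid polydisc $|t_i|\le|\pi|^a$.

Let $\Gamma\subseteq\overline G$ be a nonzero abelian subvariety, and put
$$U=\{\omega_0\in\Omega_G\otimes K_v:\omega_0|_\Gamma=0\}.$$
A closed $1$-form whose de Rham class vanishes is exact. So each $\omega_0\in U$ has a unique analytic primitive $f$ on $]\Gamma[$ with $f(0)=0$, and $f$ depends linearly on $\omega_0$.

\begin{prop}\label{tube}
For every sufficiently large $a$ there is a constant $C$ with the following property. Let $\omega_0\in U$ satisfy $\|\omega_0\|\le|\pi|^a$, let $f$ be its primitive, and let $1\le k\le M$ be integers. Consider the additive group of all $P\in\ZZ[z,X_0,\ldots,X_s]$ that are homogeneous of degree $k$ in the $X_i$. Then those satisfying
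$$\sup_{\Delta_a}|P(f,x)|\le|\pi|^{M-ak}$$
form a subgroup of index at most $\exp(CkM^d)$.
\end{prop}
\begin{proof}
Let $\cG/R$ be the abelian scheme extending $G$, and let $\cG'\to\cG$ be its dilatation along $\Gamma$ \cite[\S3.2]{BLR}. This is a smooth commutative group scheme with generic fiber $G_{K_v}$. Its special fiber is an extension of $\Gamma$ by the vector group $\Lie\overline G/\Lie\Gamma$. Multiplication by $p$ on the special fiber therefore factors through $\Gamma$. Its image $\Gamma'$ is an abelian variety of dimension $g=\dim\Gamma\ge1$.

The formal completion $\widehat{\cG}'$ has as rigid generic fiber the closed tube of radius $|\pi|$ around $\Gamma$, which is quasi-compact and contained in $]\Gamma[$. Since $U$ is finite-dimensional, $f$ is a function on $\widehat{\cG}'$ once $a$ is large. Extend $\OO_G(1)$ to a line bundle $\cL$ on $\cG$ in such a way that the $X_i$ extend to sections, and pull it back to $\cG'$. Then $P(f,X)$ is a section of $\cL^k$ on $\widehat{\cG}'$.

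Let $J$ be the ideal of $\Gamma'$ in $\cG'$. It defines a regular immersion of codimension $c=d+1-g$. The conormal bundle of $\Gamma'$ in the special fiber is trivial, by translation, and $J/J^2$ is an extension of it by the trivial line bundle generated by $\pi$. So $J^i/J^{i+1}=\mathrm{Sym}^i(J/J^2)$ is a successive extension of $\binom{i+c-1}{c-1}$ copies of $\OO_{\Gamma'}$. Summing over $i<M$, we get
$$\mathrm{length}_R\,H^0(\cG',\cL^k/J^M\cL^k)\le M^c\,h^0(\Gamma',\cL^k)\ll M^{d+1-g}k^g\le kM^d.$$
The polynomials for which $P(f,X)$ vanishes modulo $J^M$ thus form a subgroup of index at most $\exp(CkM^d)$.

For large $a$, all points of $\Delta_a$ are integral points of $\cG'$ congruent to the origin modulo $\pi$. As $0\in\Gamma'$, local sections of $J$ have absolute value at most $|\pi|$ on $\Delta_a$. Also $|X_0|\ge|\pi|^a$ on $\Delta_a$ with respect to a local generator of $\cL$. Dividing by $X_0^k$, we see that the polynomials in this subgroup satisfy the stated inequality.
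\end{proof}

\begin{rem}
The same count at a single point of the special fiber gives $M^{d+1}$ in place of $kM^d$. The saving comes from the properness of $\Gamma'$.
\end{rem}

\section{Linear Forms in Differentials}

The \textbf{size} of an algebraic integer is the largest absolute value of its conjugates.

\subsection{Two Results from Transcendence Theory}
At the archimedean places we use the following theorem. It is the case of \cite{PW} in which the group is a power of $A$ and the logarithm is a period.

\begin{thm}[Philippon--Waldschmidt, \cite{PW}]\label{periods}
Let $A$ be an abelian variety over $K\subset\CC$, let $\omega\in\Omega_A$, and let $\gamma_1,\ldots,\gamma_r\in H_1(A(\CC),\ZZ)$. There are constants $C$ and $\kappa$ such that, for $h\ge1$ and $a_i\in\OO_K$ of size at most $e^h$, the number $\sum_ia_i\int_{\gamma_i}\omega$ is zero or has absolute value at least $\exp(-Ch^\kappa)$.
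\end{thm}

We also need a zero estimate. Recall that a connected algebraic subgroup of $\Ga\times G$ has the form $H_0\times H$, with $H_0\in\{0,\Ga\}$ and $H$ an abelian subvariety of $G$.

\begin{thm}[{Philippon, \cite[Th\'eor\`eme 2.1]{Philippon}}]\label{zero}
Let $G\subseteq\mathbb P^s$ be a complex abelian variety of dimension $d$, let $W\subseteq\Lie(\Ga\times G)$ be a subspace, and let $D,k,T\ge1$. Let $P(z,X)$ have degree at most $D$ in $z$ and be homogeneous of degree $k$ in $X$. Suppose that $P$ is not identically zero on $\Ga\times G$, and that it vanishes at the origin to order greater than $T$ along $W$. Then there is a connected subgroup $H_0\times H\ne\Ga\times G$ with
$$T^{e}D^{\dim H_0}k^{\dim H}\deg H\le C_0Dk^d.$$
Here $e$ is the codimension in $W$ of $W\cap\Lie(H_0\times H)$, and $C_0$ depends only on $G$ and its embedding.
\end{thm}

\subsection{The Lower Bound at a Finite Place}

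\begin{thm}\label{linear}
Let $G/K$ be an abelian variety with good reduction at $v$, let $\Gamma\subseteq\overline G$ be an abelian subvariety, and let $\omega_1,\ldots,\omega_d$ be a basis of $\Omega_G$. There is a constant $C$ such that, if $h\ge1$ and $\omega=\sum_ia_i\omega_i$ with $a_i\in\OO_K$ of size at most $e^h$, then
$$\omega|_\Gamma=0\qquad\text{or}\qquad\|\omega|_\Gamma\|\ge e^{-Ch}.$$
\end{thm}
\begin{proof}
We argue by induction on $d$, and we may assume that $\Gamma\ne0$. Enlarge $K$ so that every abelian subvariety of $G$ is defined over $K$, and adopt the notation of Section \ref{tubesect}. Take $a$ so large that Proposition \ref{tube} applies and that, on $\Delta_a$, we have
$$|X_i/X_0|\le|\pi|^{-a},\qquad\Bigl|\int_0\eta\Bigr|\le\|\eta\|\quad\text{for all }\eta\in\Omega_G\otimes K_v.$$
Multiplying the $\omega_i$ by a power of $p$, we may assume that $\|\omega_i\|\le|\pi|^a$.

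Let $r$ be a large integer, to be chosen independently of $h$ and $\omega$, and put
$$D=r^{2d-1},\quad k=D\lceil h\rceil,\quad T=r^2k,\quad \mu=\lceil r^2(\log r)^2\rceil,\quad M=\mu k.$$
In Steps 1 and 2 all constants are independent of $r$, $h$ and $\omega$.

Suppose that $\omega|_\Gamma\ne0$. If the distance from $\omega$ to $U$ exceeds $|\pi|^M$, then $\|\omega|_\Gamma\|\gg|\pi|^M$. Since $M=O(h)$ once $r$ is fixed, we are done in this case. So assume that $\|\omega-\omega_0\|\le|\pi|^M$ for some $\omega_0\in U$. For large $r$ we have $M\ge a$, and hence $\|\omega_0\|\le|\pi|^a$. Let $f$ be the primitive of $\omega_0$, and let $y\in K[[t]]$ be the primitive of $\omega$ with $y(0)=0$. On $\Delta_a$ we then have $|y|\le1$, $|f|\le1$ and $|y-f|\le|\pi|^M$.

\medskip\noindent\emph{Step 1: the auxiliary polynomial.}
Choose $\binom{k+d}{d}\ge k^d/d!$ monomials of degree $k$ in the $X_i$ that are linearly independent on $G$. Consider the integer combinations of their products with $1,z,\ldots,z^D$. By Proposition \ref{tube} and the pigeonhole principle, there is a nonzero such combination $P$ satisfying the inequality of that proposition, whose largest coefficient $\|P\|$ obeys
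\begin{equation}\label{siegel}
\log\|P\|\le C_1\frac{kM^d}{Dk^d}=C_1\frac{\mu^dk}{D}.
\end{equation}
It is not identically zero on $\Ga\times G$. Write $F=P(y,x)=\sum_\nu F_\nu t^\nu\in K[[t]]$. Replacing $f$ by $y$ changes $P(f,x)$ by at most $|\pi|^{M-ak}$ on $\Delta_a$. Cauchy's inequality therefore gives
\begin{equation}\label{small}
\mathrm{ord}_v(F_\nu)\ge M-ak-a|\nu|\ge M-2aT\qquad(|\nu|\le T).
\end{equation}

\medskip\noindent\emph{Step 2: the coefficients with $|\nu|\le T$ vanish.}
The functions $X_i/X_0$, and the coefficients of the $\omega_i$ in the basis $dt_j$, are algebraic power series. By Eisenstein's theorem there is an integer $N\ge1$ such that $Nu(Nt)\in\OO_K[[t]]$ for each of these series $u$. By Euler's formula, the homogeneous part of degree $n$ of $y(Nt)$ then lies in $n^{-1}\OO_K[t]$.

If $n_1\ge\cdots\ge n_i\ge1$ have sum at most $T$, then $n_j\le T/j$. So for $i\le D$ the product $n_1\cdots n_i$ divides
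$$\delta=\prod_{j=1}^D\mathrm{lcm}(1,\ldots,\lfloor T/j\rfloor),$$
and Chebyshev's estimate gives $\log\delta\ll T\log2D$. It follows that $\xi=\delta N^{k+T}F_\nu$ lies in $\OO_K$ for $|\nu|\le T$.

At each archimedean place the series $u$ converge on a fixed polydisc, on which $|y|\ll e^h$. Since $Dh\le k\le T$, Cauchy's inequality bounds every conjugate of $F_\nu$ by $\|P\|e^{O(T)}$. If $\xi\ne0$, its norm has absolute value at least $2^{M-2aT}$ by \eqref{small}. Hence
$$M\le C_2(\log\|P\|+T\log2D).$$
Dividing by $k$ and using \eqref{siegel}, we obtain
$$\mu\le C_2\Bigl(C_1\mu\,\frac{\mu^{d-1}}{D}+r^2\log2D\Bigr).$$
As $r\to\infty$ we have $\mu^{d-1}=o(D)$ and $r^2\log2D=o(\mu)$. So this inequality fails for large $r$, and $F_\nu=0$ whenever $|\nu|\le T$.

\medskip\noindent\emph{Step 3: the zero estimate.}
Embed $K$ in $\CC$ and let $W=\{(\omega(u),u):u\in\Lie G\}$. Near the origin, the analytic subgroup with Lie algebra $W$ is the graph of $y$. Thus $P$ vanishes to order greater than $T$ along $W$. Let $H_0\times H$ be the subgroup given by Theorem \ref{zero}, and put $d'=\dim H$. There are three cases.
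\begin{enumerate}
\item If $H_0=\Ga$, then $e=d-d'\ge1$. This gives $r^2\le C_0$.
\item If $H_0=0$ and $\omega$ does not vanish on $H$, then $e=d-d'+1$. This gives $T\le C_0D$, and again $r^2\le C_0$.
\item If $H_0=0$ and $\omega$ vanishes on $H$, then $e=d-d'$. This gives $r^{2(d-d')}\deg H\le C_0r^{2d-1}$.
\end{enumerate}
We now fix $r>\max(C_0,1)$, large enough for the preceding steps. Only the third case can occur, and in it $H\ne0$ and $\deg H\le C_0D$. An abelian variety has finitely many abelian subvarieties of bounded degree. So $H$ belongs to a finite set which does not depend on $h$ or $\omega$.

\medskip\noindent\emph{Step 4: descent.}
Let $q:G\to G_1=G/H$ be the quotient map. The variety $G_1$ has good reduction at $v$, and we put $\Gamma_1=\overline q(\Gamma)$. Since $\omega$ vanishes on $H$, we have $\omega=q^*\omega'$ with $\omega'\in\Omega_{G_1}$. In a fixed basis of $\Omega_{G_1}$, a fixed integer multiple of $\omega'$ has coordinates in $\OO_K$ of size $e^{O(h)}$. The class $\omega|_\Gamma$ is the image of $\omega'|_{\Gamma_1}$ under the injection $H^1(\Gamma_1)\to H^1(\Gamma)$. The induction hypothesis, applied to the finitely many pairs $(G_1,\Gamma_1)$, now gives $\|\omega|_\Gamma\|\ge e^{-Ch}$.
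\end{proof}

\section{Diophantine Bounds}

\subsection{Finite Places}

\begin{proof}[Proof of Theorem \ref{lifting}]
Enlarge $K$ so that the endomorphisms of $B$ are defined over $K$ and all homomorphisms $\overline B\to\overline A$ are defined over $\FF$. Let $\phi_1,\ldots,\phi_s$ be a basis of $\Hom(\overline B,\overline A)$. Put $G=A^s$ and $\phi=(\phi_i):\overline B\to\overline G$, and let $\Gamma$ be the image of $\phi$.

Suppose that $\psi$ lifts to $R_n$ and that no positive multiple of $\psi$ lifts to characteristic zero. By Lemma \ref{messing}, $0<\|\ob(\psi)\|\ll|\pi|^n$. By \eqref{kernel}, some member $\eta$ of a fixed basis of $\Omega_A$ then satisfies
\begin{equation}\label{upper}
0<\|\chi(\theta^*)\psi^*\eta\|\ll|\pi|^n.
\end{equation}
Write $\psi\circ\theta^j=\sum_ib_{ij}\phi_i$ with $b_{ij}\in\ZZ$, and put $a_i=\sum_jc_jb_{ij}\in\OO_K$. The $a_i$ have size $O(\|\psi\|)$, and
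$$\chi(\theta^*)\psi^*\eta=\sum_ia_i\phi_i^*\eta=\phi^*\omega,\qquad\text{where }\omega=\sum_ia_i\,\mathrm{pr}_i^*\eta\in\Omega_G.$$
Now $\phi^*\omega$ is the image of $\omega|_\Gamma$ under the injection $H^1(\Gamma)\to H^1(\overline B)$, and it is nonzero. Theorem \ref{linear} gives $\|\phi^*\omega\|\gg(2+\|\psi\|)^{-C}$. Comparing this with \eqref{upper} proves the theorem.
\end{proof}

From now on $\cY$ is of unitary type, $A$ is its Kuga--Satake variety, and $\iota:B\to A$ is the subvariety of Lemma \ref{factor}.

\begin{prop}\label{finite}
For each prime $v$ there is a constant $C$ such that every nonzero $\beta\in\Lambda_n$ satisfies $n\le C\log(2+Q(\beta))$.
\end{prop}
\begin{proof}
Put $\psi=\beta\circ\overline\iota$. This homomorphism lifts to $R_n$, and it is nonzero because $\beta$ is an isogeny. As $\psi$ depends linearly on $\beta\in\Lambda_1$, we have $\|\psi\|\ll Q(\beta)^{1/2}$. By Theorem \ref{lifting} it is enough to show that no positive multiple $j\psi$ is the reduction of a homomorphism $\widetilde\psi:B_{\overline K}\to A_{\overline K}$.

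Suppose that it is, and choose a prime $\ell$ with $v\nmid\ell$. The $\ell$-adic realization of $\widetilde\psi$ is the restriction of that of $j\beta$, so it lies in $\rho(V_\sigma)\otimes\QQ_\ell$. The Betti realization of $\widetilde\psi$ is rational, and therefore lies in $\rho(V_\sigma)$. It is a nonzero Hodge class, which contradicts Lemma \ref{restrict}.
\end{proof}

\subsection{Archimedean Places}

\begin{prop}\label{arch}
For each $\sigma$ there are constants $C$ and $\kappa$ such that, if $\lambda\in L_\sigma$ satisfies $Q(\lambda)=m\ge1$ and $|Q(\lambda^-)|\le m$, then
$$|Q(\lambda^-)|\ge\exp\bigl(-C(\log3m)^\kappa\bigr).$$
\end{prop}
\begin{proof}
Regard $K$ as a subfield of $\CC$ through $\sigma$. The hypotheses imply that $\lambda$ has length $O(\sqrt m)$. Put $\psi=\rho(\lambda):H_1(B,\ZZ)\to H_1(A,\ZZ)$, and let $\psi^*$ be its transpose on complex cohomology.

By Lemma \ref{restrict}, $\psi$ is not a Hodge class. Since it is real, this means that $\psi^*$ does not carry $\Omega_A$ into $\Omega_B\otimes\CC$. By \eqref{kernel}, there are members $\eta$ and $\gamma$ of fixed bases of $\Omega_A$ and $H_1(B,\ZZ)$ for which
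$$I=\int_\gamma\chi(\theta^*)\psi^*\eta=\sum_jc_j\int_{\psi\theta^j\gamma}\eta\ne0.$$
The vector $\lambda-\lambda^-$ has type $(0,0)$ and so contributes nothing to $I$. Hence $|I|\ll|Q(\lambda^-)|^{1/2}$. On the other hand, expanding the cycles $\psi\theta^j\gamma$ in a basis $(\gamma_i)$ of $H_1(A,\ZZ)$ gives $I=\sum_ia_i\int_{\gamma_i}\eta$, with $a_i\in\OO_K$ of size $O(\sqrt m)$. We conclude by Theorem \ref{periods}.
\end{proof}

\section{Main Theorems}

\subsection{Counting Lattice Points}
We collect two standard estimates for quadrics.

\begin{lem}\label{count}
Let $Q$ be a nondegenerate integral quadratic form on $\ZZ^{b+2}$, with $b\ge3$, which is positive definite on some sublattice of rank $3$. Fix $c\ge1$, and let $\mathcal S_m$ be the set of $\lambda\in\ZZ^{b+2}$ with $Q(\lambda)=m$ and $|\lambda|\le c\sqrt m$.
\begin{enumerate}
\item We have $\#\mathcal S_m\ll m^{b/2}$.
\item For any $\eta>0$, an affine hyperplane contains $O(m^{(b-1)/2+\eta})$ points of $\mathcal S_m$, uniformly in the hyperplane.
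\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from the circle method \cite{HB}, the singular series being bounded in five or more variables.

For (2), let $\Lambda_0$ be a primitive positive definite sublattice of rank $3$. We first claim that an affine plane parallel to a subspace of $\Lambda_0\otimes\mathbb R$ contains $O(m^\eta)$ points of $\mathcal S_m$. We may assume that it contains three of them. They are not collinear, since $Q$ is definite in the directions of the plane. The lattice points of the plane are therefore of the form $\lambda_0+u_1e_1+u_2e_2$ with $u_i\in\ZZ$, where $\lambda_0,e_1,e_2$ are integer vectors of length $O(\sqrt m)$. Completing the square turns the equation $Q=m$ into $w_1^2+\delta w_2^2=n$, with integers $\delta\ge1$ and $n\le m^{O(1)}$. The divisor bound gives the claim.

The set $\mathcal S_m$ meets $O(m^{(b-1)/2})$ cosets of $\Lambda_0$. If the hyperplane is not parallel to $\Lambda_0$, it meets the span of each coset in a plane, and the claim applies. If it is parallel to $\Lambda_0$, it contains only $O(m^{(b-2)/2})$ of these cosets. In each of them the points of $\mathcal S_m$ lie on $O(m^{1/2})$ planes, and the claim applies again.
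\end{proof}

\subsection{Local Contributions}

\begin{prop}\label{localfinite}
For every prime $v$, we have $(\cY.\cZ(m))_v=o(m^{b/2}\log m)$.
\end{prop}
\begin{proof}
Adding orthogonal summands, we embed $\Lambda_1$ in a positive definite lattice of rank $b+2$, to which we apply Lemma \ref{count}. Fix $\epsilon>0$ and consider the sum in Theorem \ref{global}(3). By Lemma \ref{count}(1), the terms with $n\le\epsilon\log m$ contribute $O(\epsilon m^{b/2}\log m)$, with a constant independent of $\epsilon$.

Let $n>\epsilon\log m$. By Proposition \ref{finite} there is $\delta\in(0,1/2)$, depending on $\epsilon$, such that the nonzero vectors of $\Lambda_n$ have length $\gg m^\delta$. The vectors of $\Lambda_n$ of length $\sqrt m$ then lie on $O(m^{1/2-\delta})$ affine hyperplanes. This is clear if $\Lambda_n$ has rank less than $b+2$. Otherwise it follows by considering the last coordinate in a reduced basis of $\Lambda_n$. By Lemma \ref{count}(2), the $n$th term is $O(m^{b/2-\delta/2})$, uniformly in $n$. Proposition \ref{finite} also shows that only $O(\log m)$ terms are nonzero. So these terms contribute $o(m^{b/2})$, and the result follows since $\epsilon$ is arbitrary.
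\end{proof}

\begin{prop}\label{localarch}
For every $\sigma$, we have $\Sigma_\sigma(m)=o(m^{b/2}\log m)$.
\end{prop}
\begin{proof}
The vectors occurring in $\Sigma_\sigma(m)$ belong to $\mathcal S_m$ for a fixed $c$. Fix $\epsilon\in(0,1)$. By Lemma \ref{count}(1), those with $|Q(\lambda^-)|\ge m^{1-\epsilon}$ contribute $O(\epsilon m^{b/2}\log m)$.

Identify $L_\sigma$ with $\ZZ^{b+2}$. Let $e(\lambda)$ be a nonzero real linear form in $\lambda^-$, scaled so that one of its coefficients as a form in $\lambda$ equals $1$. The remaining vectors satisfy $|e(\lambda)|\ll m^{(1-\epsilon)/2}$. Put $\delta=\epsilon/(2b+6)$. By Dirichlet's theorem there are an integer $1\le q\ll m^{(b+2)\delta}$ and an integral linear form $u$ such that the coefficients of $qe-u$ are at most $m^{-\delta}$ in absolute value. For $m>1$ we have $u\ne0$, by the scaling of $e$. On the remaining vectors,
$$|u(\lambda)|\ll m^{(b+2)\delta+(1-\epsilon)/2}+m^{1/2-\delta}\ll m^{1/2-\delta}.$$
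They therefore lie on $O(m^{1/2-\delta})$ affine hyperplanes, and by Lemma \ref{count}(2) there are $O(m^{b/2-\delta/2})$ of them. By Proposition \ref{arch}, each contributes at most a fixed power of $\log m$. Their total is $o(m^{b/2})$, and $\epsilon$ is arbitrary.
\end{proof}

\subsection{The $S$-Integrality Property}

\begin{proof}[Proof of Theorem \ref{main}]
Parts (1) and (2) of Theorem \ref{global}, together with Proposition \ref{localarch}, give
$$\sum_v(\cY.\cZ(m))_v\log Nv=[K:\QQ]\,w(m)+o(m^{b/2}\log m).$$
By Proposition \ref{localfinite}, the primes in $S$ contribute $o(m^{b/2}\log m)$ to the left side. Since $w(m)\asymp m^{b/2}\log m$, the sum over $v\notin S$ has this order of magnitude. In particular it is nonzero for all large $m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{K3}]
Let $L$ be the transcendental lattice of $X$, with $Q(\lambda)=-(\lambda.\lambda)/2$. It is maximal of signature $(b,2)$ with $b\ge3$. As in \cite[\S9]{SSTT}, after a finite extension of $K$ the surface $X$ defines a point $\cY\in\cM(\OO_K)$ whose Hodge structure is $L\otimes\QQ$, up to a Tate twist. This point lies on no special divisor and is of unitary type.

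For all but finitely many $v$, the special endomorphisms of the Kuga--Satake variety of the primitive cohomology of $X_{\overline v}$ correspond to the classes $\alpha\in\Pic(X_{\overline v})$ orthogonal to the polarization, with $Q=-\alpha^2/2$ \cite{MP}. The special endomorphisms for the sublattice $L$ are those orthogonal to $\Pic(X_{\overline K})$ \cite[\S4]{AGHM}. We add the finitely many exceptional primes to $S$ and apply Theorem \ref{main}.
\end{proof}

\end{document}
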